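\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\eu}{eu}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\tE}{\widetilde E}

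\begin{document}

\title{On periodic self-maps for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$ we determine, up to passage to powers, the possible degrees and geometric fixed points of periodic self-maps of finite $G$-spectra. The answer is a list of necessary and sufficient numerical conditions, indexed by the subquotients of $G$ that are cyclic $p$-groups or circles. It extends the periodicity theorem of Burklund--Hausmann--Levy--Meier for finite groups, and it contains an obstruction at height zero that has no finite counterpart. As an application we determine, up to powers, the degree functions of stable $G$-maps between representation spheres.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The large-scale structure of finite $p$-local spectra is described by the nilpotence, thick subcategory and periodicity theorems \cite{DHS88,HS98}. The last of these says that a finite spectrum of type $n$ has a $v_n$-self map, and that it has essentially no other central self-maps. For a compact Lie group $G$, Barthel, Greenlees and Hausmann \cite{BGH20} proved the analog of the nilpotence theorem. Extending \cite{BS17}, they also showed that the thick tensor-ideal generated by a finite $G$-spectrum is determined by the types of its geometric fixed points, and they found the possible type functions for abelian $G$. For finite $G$ these are now known as well \cite{OAI26,BHLM26}.

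Equivariant periodicity is harder even to formulate. The degree of a self-map is a virtual representation, and its geometric fixed points are self-maps of spectra of different types which constrain one another. Examples and general properties were found in \cite{BGL22,Bal23,BC24,BHZ25}. Recently Burklund, Hausmann, Levy and Meier \cite{BHLM26} proved a periodicity theorem for all finite groups.

In this paper we solve the problem for all compact Lie groups. Three things change in positive dimension. Circle subquotients relate self-maps of the \emph{same} height. There are infinitely many conjugacy classes of subgroups to glue. Most notably, at height zero there is an obstruction that depends on subgroups outside the support. Because of it, two finite $G$-spectra can generate the same tensor-ideal and yet have different periodicities.

\subsection*{Statement of the results}
We work $p$-locally. Let $\Sub(G)/G$ be the space of conjugacy classes of closed subgroups. Let $X$ be a finite $G$-spectrum, let $t(H)$ be the type of $\Phi^HX$, and put
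\[ \supp(t)=\{(H,n)\mid t(H)\le n<\infty\}. \]
We call $n$ the height of $(H,n)$. Let $\alpha$ be a virtual complex representation and put $\delta(H)=\dim_{\mathbb C}\alpha^H$. Since we allow multiples of $\alpha$, this covers real representations too. Let $v_n\in MU_*$ be the coefficient of $x^{p^n}$ in the $p$-series, so that $v_0=p$.

A \emph{periodic datum} of degree $\alpha$ is a locally constant function $H\mapsto s_H\in MU_{2\delta(H)}$ on $\Sub(G)/G$ such that each non-zero $s_H$ has one of the following forms:
\begin{itemize}
\item $t(H)=0$ and $s_H\in\Z_{(p)}$, in which case $k(H)$ denotes its $p$-adic valuation;
\item $0<t(H)<\infty$ and $s_H=v_{t(H)}^{k(H)}$ for an integer $k(H)\ge0$.
\end{itemize}
A self-map $v\colon S^{N\alpha}\wedge X\to X$ with $N\ge1$ \emph{realizes} $s$ if $K(n)_*\Phi^Hv$ is multiplication by $s_H^N$ for all $H$ and all $0\le n\le\infty$. Thus $\Phi^Hv$ is nilpotent, a $v_{t(H)}$-self map or an equivalence, as prescribed by $s_H$. We call $v$ \emph{central} if $v\wedge X\simeq X\wedge v$. Every central self-map has a power that realizes a periodic datum (\cref{rem:central}). The \emph{locus} of $s$ is
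\[ U=\{(H,n)\in\supp(t)\mid s_H\ne0\text{ in }K(n)_*\}. \]

An \emph{edge} $(H,n)\to(K,n')$ is a normal inclusion $K\lhd H$ for which either $Q=H/K$ is a non-trivial cyclic $p$-group and $n'=n+1$, or $Q$ is a circle and $n'=n$. Suppose that the edge starts in $U$, and write $\alpha^K=\sum m_\chi\chi$ as a sum of characters of $Q$. Its \emph{excess} is
\[
\eps=\begin{cases}
\displaystyle\Big(1-\frac1p\Big)|Q|^{n+1}k(H)-\sum_{\chi\ne1}m_\chi|\ker\chi|^{n+1}&\text{if $Q$ is cyclic},\\[3mm]
\displaystyle-\sum_{\chi\ne1}m_\chi|\ker\chi|_p^{\,n}&\text{if $Q$ is a circle},
\end{cases}
\]
where $|\cdot|_p$ is the $p$-part of the order. Finally, if $\beta=\sum m_\chi\chi$ is a virtual representation of a torus $T$ without trivial summand, then $\eu_T(\beta)=\prod c_1(\chi)^{m_\chi}$ denotes its Euler class in the fraction field of $H^*(BT;\Q)$.

\begin{theorem}[Periodicity]\label{thm:main}
Let $G$ be a compact Lie group, $t$ the type function of a finite $p$-local $G$-spectrum and $s$ a periodic datum. The following are equivalent.
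\begin{enumerate}
\item Every finite $G$-spectrum with type function $t$ has a self-map realizing $s$.
\item Every such $G$-spectrum has a central self-map realizing $s$.
\item The following three conditions hold.
\begin{itemize}
\item[(P1)] An edge that starts in $\supp(t)$ and ends in $U$ starts in $U$.
\item[(P2)] An edge that starts in $U$ has $\eps\ge0$, with equality if and only if it ends in $U$.
\item[(P3)] If $(H,0)\to(K,0)$ is an edge in $U$ and $T$ is a torus with $H/K\subseteq T\subseteq W_GK$, then $s_K\cdot\eu_T(\alpha^K-\alpha^H)=\pm s_H$.
\end{itemize}
\end{enumerate}
Conditions \textup{(P1)} and \textup{(P2)} hold as soon as one $X$ has a self-map realizing $s$. If $U$ has no point of height zero, any two self-maps of $X$ realizing $s$ have a common power.
\end{theorem}

Condition (P3) is empty if $G$ is finite or $X$ is rationally trivial. In these cases the theorem is a criterion for each individual $X$. In general (P3) does not follow from the other two conditions, see \cref{ex:torus}. We do not estimate the exponent $N$.

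For the sphere spectrum the answers at the various primes can be combined. Given a stable $G$-map $f\colon S^{N\alpha}\to S^0$, let $\deg_Hf$ be the degree of $\Phi^Hf$ if $\delta(H)=0$, and zero otherwise. The function $\deg f$ determines $f$ up to nilpotent elements. We write $z$ for the tautological character of the circle $\T$.

\begin{theorem}[Degrees of maps of representation spheres]\label{thm:degrees}
Let $G$ be a compact Lie group and let $d\colon\Sub(G)/G\to\Z_{\ge0}$ be a function that vanishes wherever $\delta\neq0$. There are $N\ge1$ and an integral stable $G$-map $f\colon S^{N\alpha}\to S^0$ with $\deg f=d^N$ if and only if $d$ is locally constant and the following hold for all $K\lhd H$.
\begin{enumerate}
\item Suppose that $H/K\cong\T$ and $\alpha^K=\sum m_jz^j$. If $d(H)=0$, then $d(K)=0$. If $d(H)\ne0$, then $\delta(K)\le0$, and in the case of equality $d(K)=d(H)\prod_{j\ne0}|j|^{-m_j}$.
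\item Suppose that $H/K$ is a non-trivial cyclic $p$-group for some prime $p$. If $p\mid d(H)$, then $p\mid d(K)$. If $d(H)\ne0$, then
\[ \frac1{|H/K|}\sum_{g\in H/K}\delta(\langle K,g\rangle)\le\Big(1-\frac1p\Big)\nu_p(d(H)), \]
with equality if and only if $p\nmid d(K)$.
\end{enumerate}
\end{theorem}

For $G=C_2$ this is the asymptotic form of Landweber's answer \cite{Lan69} to a question of Bredon. For cyclic $p$-groups the question was studied in \cite{BHZ24}.

\begin{remark}
For finite $G$, the existence part of \cref{thm:main} is \cite[Thm.~1.10]{BHLM26} in different notation. The numbers $l_H(H')$ defined there are the excesses of the edges starting at $(H,t(H))$. Necessity is stated there for the self-maps that come from the periodicity sheaf \cite[Rem.~1.12]{BHLM26}; here it is proved without any centrality assumption.

As in \cite{BHLM26}, our proof passes to complex cobordism and then to abelian subquotients. That paper uses equivariant Lazard rings and two forthcoming papers of Burklund, and we use neither. The descent from $MU$ that we need should be attributed to Burklund, whose general theorem is announced in \cite[Sec.~2]{BHLM26}. We give a direct proof in the appendix. The projective bundle argument in \cref{sec:sufficient} goes back to Quillen, see \cite{MNN19}. The factorization in \cref{lem:factor} is in the spirit of Drinfeld's level structures and of \cite{HM25}.
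\end{remark}

\section{Recollections}

We fix $X$, $t$, $\alpha$ and $s$ as above, and put $R=F(X,X)$. Conditions (P1)--(P3) are unchanged when $(\alpha,s)$ is replaced by $(N\alpha,s^N)$, and we make this replacement freely. They are also inherited by subgroups and, via geometric fixed points, by subquotients.

\subsection{Conventions}
Subgroups are closed, and $e$ is the trivial group. Non-equivariant spectra are regarded as $G$-spectra by inflation. A \emph{$G$-ring} is an $\mathbb E_1$-algebra in genuine $G$-spectra, and $\pi^G_\star$ denotes homotopy groups in the degrees $N\alpha+i$. Since $\alpha$ is complex, $S^\alpha$ contributes no signs and $\Phi^HS^\alpha$ is canonically $S^{2\delta(H)}$ up to homotopy.

An element $u\in\pi^G_{N\alpha}E$ is \emph{central} if $u\wedge1=1\wedge u$ in $\pi^G_{N\alpha}(E\wedge E)$. It then commutes with $\pi_\star^GE$. By the K\"unneth formula, a central self-map of $X$ acts on each $K(n)_*\Phi^HX$ by a scalar.

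The \emph{isotropy} of $E$ is the set of $H$ with $\Phi^HE\ne0$. For $K\lhd G$, the functor $\Phi^K$ identifies $G/K$-spectra with the $G$-spectra whose isotropy consists of subgroups containing $K$ \cite[Sec.~II.9]{LMS86}.

\subsection{Subgroups and supports}\label{sec:subgroups}
An inclusion is \emph{cotoral} if it is normal with quotient a torus. We use the following results of \cite{BGH20}.
\begin{itemize}
\item The space $\Sub(G)/G$ is profinite, subgroups near $H$ are subconjugate to $H$, and type functions are locally constant (Props.~4.1 and 4.3). In particular $\delta$ is locally constant, as one sees from the cofibers of Euler classes or from characters.
\item If $G$ is abelian, the cotoral subgroups of $H$ form a clopen set (proof of Lem.~7.2).
\item An edge that starts in the support of a finite $G$-spectrum ends in it. If $K$ is not conjugate to a cotoral subgroup of $H$, there is a finite $G$-spectrum of positive type at $K$ and of type zero at $H$ (Thm.~6.2).
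\item Each $K$ has a maximal cotoral extension $\omega(K)$, unique up to conjugacy. The map $\omega$ is a continuous retraction onto the space $\Omega_G$ of conjugacy classes with finite Weyl group (Sec.~6).
\end{itemize}
The rational Burnside ring is the ring of locally constant functions $\Omega_G\to\Q$. Such a function acts on $\Phi^K$ by its value at $\omega(K)$ \cite[Ch.~5]{tD79}.

For a closed subset $C\subseteq\Sub(G)/G$, let $C^+$ be the set of cotoral extensions of its members. Let $L_C$ be the finite localization away from the finite $G$-spectra that have positive type at all points of $C$. It is smashing, and
\[ \Phi^HL_C\bS\simeq\bS_\Q\quad\text{for }H\in C^+,\qquad \Phi^HL_C\bS\simeq0\quad\text{otherwise}. \]
Indeed, if $H\notin C^+$, then by the third item and compactness of $C$ some finite smash product has positive type on $C$ and type zero at $H$.

\subsection{Nilpotence}\label{sec:nilpotence}
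An element of $\pi^G_\star E$ is nilpotent if and only if all its geometric fixed points are \cite[Rem.~3.16, Prop.~3.17]{BGH20}. Non-equivariantly, nilpotence is detected by $MU$, and also by the $K(n)$ with $n\le\infty$ \cite{DHS88,HS98}.

Let $E$ be a $G$-ring under $R$. We call $u\in\pi^G_{N\alpha}E$ \emph{compatible} with $s$ if $\Phi^Hu-s_H^N$ is nilpotent in $MU_*\Phi^HE$ for every $H$. Put $I_n=(v_0,\dots,v_{n-1})$. The generators of $I_{t(H)}$ are nilpotent in $MU_*\Phi^HE$, and $s_H$ is invariant modulo $I_{t(H)}$. Hence it is equivalent to ask for nilpotence in all $K(n)_*\Phi^HE$. If $E$ is an $MU$-algebra, it is also equivalent to ask for nilpotence in $\pi_*\Phi^HE$. In particular, a self-map that realizes $s$ is compatible with $s$.

\begin{lemma}\label{lem:open}
Let $u\in\pi^G_{N\alpha}E$ and $c\in MU_*$. The set of $H$ for which $\delta(H)=|c|/2N$ and $\Phi^Hu-c$ is nilpotent in $MU_*\Phi^HE$ is open.
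\end{lemma}
\begin{proof}
The ring $MU_*\Phi^HE$ is the colimit of the rings $\pi_*^H(MU\wedge E\wedge S^{\infty V})$ over the $H$-representations $V$ with $V^H=0$. Suppose that $V$ contains the non-trivial constituents of $\alpha|_H$. Then Euler classes identify $S^\alpha$ with $S^{2\delta(H)}$ after smashing with $S^{\infty V}$. So $u-c$ is defined at this stage, and it is nilpotent if $V$ is large. Apply $\Phi^K$ for the subgroups $K\subseteq H$ with $V^K=0$. These form a neighbourhood of $H$.
\end{proof}

\begin{remark}\label{rem:central}
For a finite spectrum $Y$ of type $n$, $K(n)$-homology maps the center of $[Y,Y]_*$ by an $F$-isomorphism to $\F_p[v_n]$, or to $\Z_{(p)}$ if $n=0$ \cite[Thm.~11]{HS98}. Together with \cref{lem:open}, this shows that $v^{p-1}$ realizes a periodic datum whenever $v$ is central.
\end{remark}

\subsection{Borel theories}\label{sec:borel}
Let $A$ be abelian, and let $B$ be an algebra over the Borel theory of a complex oriented commutative ring spectrum. Then $\pi_*^AB$ is an algebra over $MU^*(BA)$. We use Thom isomorphisms to identify $\pi^A_{N\alpha}B$ with $\pi^A_{2N\dim\alpha}B$. Write $x_\chi$ for the Euler class of a character, and put $\eu(\sum m_\chi\chi)=\prod x_\chi^{m_\chi}$. The localization theorem (see \cite[Prop.~3.20]{GM95}) gives
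\begin{equation}\label{eq:loc}
\pi_*\Phi^HB=(\pi_*^HB)\big[x_\chi^{-1}:\chi|_H\ne1\big],\qquad
\Phi^Hu=\eu(\alpha-\alpha^H)^N\cdot u
\end{equation}
for $u\in\pi^A_{N\alpha}B$.

\section{Periodicity at height zero}\label{sec:zero}

In this section we assume (P1)--(P3). After doubling $\alpha$, all signs in (P3) are positive. Put $U_0=\{H\mid(H,0)\in U\}$ and $L=L_{U_0}$. A cotoral inclusion is a composite of circle edges, so (P1) shows that the isotropy of $LR$ is $U_0$.

\begin{proposition}\label{prop:zero}
There is a central element $u_0\in\pi^G_\alpha LR$ with $\Phi^Hu_0=s_H$ for all $H\in U_0$.
\end{proposition}

We first treat a special case.

\begin{lemma}\label{lem:zeroabelian}
Let $G=A$ be abelian, and let $C$ be the set of $K\in U_0$ that are cotoral in $A$. If $E$ is a rational $A$-ring with isotropy in $C$, there is a central $u\in\pi_\alpha^AE$ with $\Phi^Ku=s_K$ for all $K\in C$.
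\end{lemma}
\begin{proof}
Cotoral inclusion generates an equivalence relation on $C$. Its classes are open, so there are finitely many and they are closed. On geometric fixed points one sees that $E$ is the product of its localizations at these classes. We may therefore assume that $C$ is a single class and that $E=L_CE$.

For $K\in C$ consider the rational function $s_K\eu_{A/K}(\alpha^K-\alpha^A)$ in the fraction field of $H^*(BA;\Q)$. A cotoral inclusion in $C$ is a composite of edges in $U$, by (P1). So this function does not depend on $K$, by (P3). Write it as $c\prod c_1(\chi_i)^{m_i}$, with $c\in\Q^\times$, $m_i\ne0$ and pairwise non-proportional factors. Each $\chi_i$ has a multiple that is trivial on any given $K\in C$. By compactness, every member of $C$ lies in one of finitely many members. Replacing the $\chi_i$ by multiples, we can thus assume that they are trivial on all $K\in C$. Put
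\[ \gamma=\sum m_i(\chi_i-1),\qquad \beta=\alpha-\gamma. \]

The representation $\gamma$ has dimension zero and is pulled back from $\bar A=A/\bigcap\ker\chi_i$. Its rational Thom class is an equivalence $S^\gamma\wedge\Gamma\to\Gamma$, where $\Gamma=(E\bar A_+)_\Q$. Since $\Gamma\wedge E\simeq E$, it defines $\theta\in\pi^A_\gamma E$ with $\Phi^K\theta=1$ for $K\in C$. This element is central, because the two projections $\Gamma\wedge\Gamma\to\Gamma$ are homotopic equivalences.

For $K\in C$ we have $\dim\beta^K=0$ and $s_K\eu_{A/K}(\beta^K-\beta^A)=c$. So the multiplicities in $\beta^K$ add up to zero along each line of non-trivial characters of $A/K$. It follows that $\dim\beta^{K'}=0$ for all $K'\in C^+$. Hence all geometric fixed points of $M=S^{-\beta}\wedge L_C\bS$ are connective.

Such an $M$ is connective, and $\pi_0^AM\to\pi_0\Phi^AM$ is surjective. This follows from isotropy separation by induction on $A$, since by the Wirthm\"uller isomorphism the cells $A/H_+\wedge M$ with $H\ne A$ have connective fixed points. Choose $w\in\pi^A_\beta L_C\bS$ with $\Phi^Aw=c$. Formula \eqref{eq:loc} for the rational Borel cohomology of $A/K$ gives $\Phi^Kw=s_K$. As $L_C\bS$ is an idempotent algebra, $w$ is central. Put $u=\theta w$.
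\end{proof}

\begin{proof}[Proof of \cref{prop:zero}]
The central elements of $\pi_\alpha^GLR$ form a module over the rational Burnside ring. Their geometric fixed points are rational scalars, locally constant on $U_0$ by \cref{lem:open}.

It suffices to find, for each $P\in\Omega_G$, a central element with the required values on $U_0\cap\omega^{-1}(P)$. Indeed, the set where its values are wrong is compact, so it has the required values over a neighbourhood of $P$. We can then use a partition of unity on $\Omega_G$.

Restrict to $P$, and invert the idempotents of its rational Burnside ring that take the value $1$ at $P$. The resulting localization of $LR$ has as isotropy the members of $U_0$ that are cotoral in $P$. These contain $[P,P]$, so \cref{lem:zeroabelian} applies to $P/[P,P]$. Passing to homotopy groups commutes with this localization. We obtain a central $u'\in\pi_\alpha^PLR$ with $\Phi^Ku'=s_K$ for all $K\in U_0$ that are cotoral in $P$.

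Let $u$ be the image of $u'$ under the Becker--Gottlieb transfer for $G/P$. It is central by naturality. Let $K\in U_0$ be cotoral in $P$. Then
\[ \Phi^Ku=\sum_F\chi(F)\,\Phi^{K^g}u', \]
where $F$ runs through the components of $(G/P)^K$ and $gP\in F$ is any point. The torus $P/K$ acts on $F$, so $\chi(F)$ is the number of $P$-fixed points in $F$. At such a point $g$ normalizes $P$, so $K^g$ is cotoral in $P$ and $\Phi^{K^g}u'=s_K$. Hence $\Phi^Ku=|W_GP|\,s_K$, and we divide by $|W_GP|$.
\end{proof}

\section{Realizations in equivariant ring spectra}\label{sec:realizations}

We keep the assumptions of \cref{sec:zero} and fix $u_0$. On subgroups and subquotients we use the localization and the element induced by $L$ and $u_0$. The next definition is designed so that solutions are unique up to powers and can therefore be glued.

\begin{definition}
Let $E$ be a $G$-ring under $R$. A \emph{realization} of $s$ in $E$ is an element $u\in\pi^G_{N\alpha}E$, with $N\ge1$, that is compatible with $s$ and has the same image as $u_0^N$ in $\pi_{N\alpha}^GLE$.
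\end{definition}

Powers of realizations are realizations, and so are their images under maps of $G$-rings under $R$. If $u$ is compatible with $s$, then geometric fixed points show that $LE$ is the mapping telescope of $pu$. Consequently, a class that vanishes in $LE$ is killed by a power of $pu$. Moreover, every class in $\pi^G_\star LE$ comes from $E$ after multiplication by a power of $pu$.

The following argument is adapted from \cite[Sec.~3]{HS98}; compare \cite{BC24}.

\begin{lemma}\label{lem:unique}
Any two realizations in $E$ have a common power, which is central.
\end{lemma}
\begin{proof}
Let $u$ and $u'$ be realizations, which we can assume to have the same degree. The elements $x=u\wedge1$ and $y=1\wedge u'$ of $E\wedge E^{\mathrm{op}}$ commute, and both are compatible with $s$. So $y-x$ is nilpotent by \cref{sec:nilpotence}. Since $u_0$ is central, $y-x$ vanishes after applying $L$, so it is killed by a power of $px$. The binomial expansion of $(x+(y-x))^q$ now gives $y^q=x^q$ when $q$ is a large power of $p$. Multiplying the two factors shows that $u^q=u'^q$, and this element is central.
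\end{proof}

\begin{lemma}\label{lem:closure}
The following hold for $G$-rings under $R$.
\begin{enumerate}[i)]
\item If $s$ is realized in $E_1$ and in $E_2$, it is realized in any pullback $E=E_1\times_{E_0}E_2$.
\item If $s$ is realized in a filtered colimit, it is realized in one of its terms.
\item Let $Z$ be a finite $G$-CW complex. If $s$ is realized in the restriction of $E$ to each isotropy group of $Z$, it is realized in $F(Z_+,E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
$i)$ By \cref{lem:unique} we can choose realizations that agree in $E_0$. They lift to some $u\in\pi^G_{N\alpha}E$. The image of the Mayer--Vietoris boundary $\partial$ is a square-zero ideal, also after applying $MU_*\Phi^H$ or $L$. So $u$ is compatible with $s$, and in $LE$ we have $u=u_0^N+\partial y$ for some $y\in\pi^G_{N\alpha+1}LE_0$. Since $u_0$ is central,
\[ u^q=u_0^{Nq}+\partial(qu^{q-1}y)\quad\text{in }\pi_\star^GLE. \]
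If $q$ is a large power of $p$, then $qu^{q-1}y$ comes from a class $y'$ in $E_0$. Then $u^q-\partial y'$ is a realization.

$ii)$ A realization lifts to some term, and the equality with $u_0^N$ holds at a later term. For each $H$ the nilpotence condition holds at some term. It then holds near $H$ by \cref{lem:open}, and $\Sub(G)/G$ is compact.

$iii)$ By $i)$ and induction on cells we can assume that $Z=G/H$. Then $\pi^G_\star F(Z_+,E)=\pi_\star^HE$, and likewise after applying $L$. The ring $MU_*\Phi^KF(Z_+,E)$ is the $MU\wedge\Phi^KE$-cohomology of the finite complex $Z^K$. Nilpotence in it can be tested at points. At the point $gH$ the condition is compatibility at the subgroup $K^g\subseteq H$.
\end{proof}

\begin{proposition}\label{prop:MU}
If $s$ is realized in $R\wedge MU$, then it is realized in $R$.
\end{proposition}

This is proved in the appendix.

\section{Euler classes in a local domain}\label{sec:euler}

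This section is algebraic and explains where the excess comes from. Let $G=A$ be abelian. Let $H$ be a subgroup whose character group $M$, written additively, has no torsion prime to $p$. For $n\ge0$ put
\[ n_1=n+\dim_{\F_p}M[p]. \]
There is a path of edges from $(H,n)$ to $(e,n_1)$.

\subsection{A change of basis}
Suppose that $(H,n)\in U$. Write $k=k(H)$ and $\alpha|_H=\sum m_\chi\chi$. Then $s_H$ is $v_n^k$ times a unit of $\Z_{(p)}$, and $\delta(H)=k(p^n-1)$.

Two characters are in the same \emph{class} if they generate the same $\Z_{(p)}$-submodule of $M_{(p)}$. A non-zero class $D$ generates a cyclic subgroup $\langle D\rangle$, which is dual to a quotient $H/H_D$. It thus defines an edge starting at $(H,n)$, and we write $\eps_D$ for its excess. We also put $\eps_0=k$. A class is \emph{primitive} if it is not contained in $pM$. In the free abelian group on the classes, define
\[
\rho_\chi=[\chi]-p^n\sum_{p\psi=\chi,\ \psi\ne0}[\psi],\qquad
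\zeta=k[0]-\sum_{\chi\ne0}m_\chi[\chi].
\]
The element $\rho_\chi$ depends only on the class $D$ of $\chi$, and we also denote it by $\rho_D$.

\begin{lemma}\label{lem:basis}
The $\rho_D$ form a basis, and $\zeta=\sum\eps_D\rho_D$. If \textup{(P1)--(P3)} hold, then $(e,n_1)\in U$ if and only if $\eps_D=0$ for all primitive $D$. In that case $\sum\eps_D=k(e)$.
\end{lemma}
\begin{proof}
No non-zero element of $M$ is infinitely divisible by $p$. So the system is unitriangular, and its inverse is given by the finite sums
\[
[\chi]=\sum_{i\ge0}p^{ni}\sum_{p^i\psi=\chi}\rho_\psi\quad(\chi\ne0),\qquad
[0]=\rho_0+\sum_{\psi\ne0\text{ torsion}}\operatorname{ord}(\psi)^n\rho_\psi.
\]
Let $Q=H/H_D$, let $0\ne\chi\in\langle D\rangle$, and let $p^i$ be the $p$-part of the order of its kernel in $Q$. The number of $\psi\in D$ with $p^i\psi=\chi$ is $p^i$ if $Q$ is finite, and one if $Q$ is a circle. A finite class has $(1-1/p)|Q|$ elements. Collecting the coefficient of $\rho_D$ in $\zeta$ therefore gives $\eps_D$.

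Define a homomorphism $\deg$ by $\deg[0]=p^n-1$ and $\deg[\chi]=-1$ for $\chi\ne0$. Then
\begin{equation}\label{eq:deg}
\deg\zeta=\delta(e),\qquad\deg\rho_\chi=p^{n_1}-1\quad\text{for }\chi\in pM.
\end{equation}

Let $D$ be primitive, let $(H_D,n')$ be the end of its edge, and put $M'=M/\langle D\rangle$. By the snake lemma, $M[p]\to M'[p]$ is surjective with kernel of order $p^{n'-n}$. So $(H_D,n')$ has the same value of $n_1$, and there is a path from it to $(e,n_1)$. If $(e,n_1)\in U$, then (P1) and (P2) give $\eps_D=0$.

We prove the converse by induction on $H$, the case $H=e$ being clear. Choose a primitive $D$, and choose it finite if $M$ has torsion. By (P2) we have $(H_D,n')\in U$. Let $\zeta'$ and $\rho'$ be the corresponding elements for this point.

By assumption $\zeta=\sum c_\chi\rho_\chi$, with all $\chi\in pM$. The projection $\chi\mapsto\bar\chi$ to $M'$ takes $\zeta$ to $\zeta'$ modulo $[0]$. For $\chi\in pM$, it maps the solutions of $p\psi=\chi$ onto those of $p\bar\psi=\bar\chi$ with fibers of size $p^{n'-n}$. So it takes $\rho_\chi$ to $\rho'_{\bar\chi}$ modulo $[0]$. Hence
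\[ \zeta'-\sum c_\chi\rho'_{\bar\chi}=a[0] \]
for some integer $a$. If $n'>0$, then $a=0$ by \eqref{eq:deg}. If $n'=0$, then $M$ and $M'$ are torsion-free and $[0]=\rho_0'$. In both cases $\zeta'$ involves no primitive class, so $(e,n_1)\in U$ by induction.

Finally, suppose that $(e,n_1)\in U$. If $n_1>0$, then $\sum\eps_D=k(e)$ by \eqref{eq:deg}. If $n_1=0$, then $H$ is a torus. Applying (P3) along a path gives $s_e\eu_H(\alpha-\alpha^H)=\pm s_H$. Let $p^{i(\chi)}$ be the largest power of $p$ dividing $\chi$. Taking $p$-adic contents gives $k(e)=k-\sum_{\chi\ne0}m_\chi i(\chi)$. This is $\sum\eps_D$, because the expansion of $[\chi]$ has exactly $i(\chi)$ non-primitive terms.
\end{proof}

\subsection{Factoring Euler classes}
Let $(\cV,\fm)$ be a local domain, and let $MU^*(BA)\to\cV$ be a ring map that sends every $x_\chi$ into $\fm$. No continuity is assumed. The characters with $x_\chi=0$ in $\cV$ form a subgroup, so they are the characters trivial on some $H\subseteq A$.

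In $\cV$, the difference $x_\chi-x_\psi$ is a unit multiple of $x_{\chi-\psi}$. So $\chi\mapsto x_\chi$ is an injective function on the character group $M$ of $H$. For $j$ prime to $p$ we have $x_{j\chi}\in(j+\fm)x_\chi$, so $M$ has no torsion prime to $p$. In the fraction field of $\cV$, put
\[ f=s_H\eu(\alpha-\alpha^H)^{-1}. \]

\begin{lemma}\label{lem:factor}
Suppose that $I_n$ maps to zero in $\cV$. Then $I_{n_1}$ maps into $\fm$. If $(H,n)\in U$, then
\[ f=c\prod_D\lambda_D^{\eps_D}. \]
Here $c$ is a unit whose residue comes from $\Z_{(p)}^\times$, and the $\lambda_D$ lie in $\cV$. If $D$ is primitive, then $\lambda_D=x_\chi$ for some $\chi\in D$. Otherwise $\lambda_D\equiv\pm v_{n_1}$ modulo $\fm$.
\end{lemma}
\begin{proof}
Modulo $I_n$, the $p$-series is $g(x^{p^n})$ for a power series $g=\sum g_iy^i$ over $MU_*$ with $g_{p^j}=v_{n+j}$. Let $\chi\in pM$, and let $\psi_1,\dots,\psi_q$ be the solutions of $p\psi=\chi$, so that $q=p^{n_1-n}$. Lift them to characters of $A$ and put $a_i=x_{\psi_i}^{p^n}$.

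The divided differences $g[a_1,\dots,a_i]$ are power series in the $a_j$ with constant term $g_{i-1}$. So they are elements of $MU^*(BA)$. Newton's formula
\[
g(y)=\sum_{i=1}^{q}g[a_1,\dots,a_i]\prod_{j<i}(y-a_j)+g[a_1,\dots,a_q,y]\prod_{j\le q}(y-a_j)
\]
holds in $MU^*(BA)[[y]]$. In $\cV$ the $a_i$ are distinct and $g(a_i)=x_\chi$ for all $i$. The recursion for divided differences therefore shows that $g[a_1,\dots,a_i]=0$ in $\cV$ for $1<i\le q$. Thus $g_1,\dots,g_{q-1}\in\fm$, which gives the first claim.

Now take the constant coefficient in Newton's formula if $\chi\ne0$, and the linear coefficient if $\chi=0$. This gives
\[
x_\chi=\lambda_\chi\prod_{p\psi=\chi}x_\psi^{p^n}\quad(\chi\ne0),\qquad
v_n=\lambda_0\prod_{p\psi=0,\ \psi\ne0}x_\psi^{p^n},
\]
where $\lambda_\chi=\pm g[a_1,\dots,a_q,0]\equiv\pm v_{n_1}$. For $\chi\notin pM$ the first formula holds with $\lambda_\chi=x_\chi$.

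Characters in the same class have the same Euler class, up to a unit of the stated kind. Under the substitution $[\chi]\mapsto x_\chi$ and $[0]\mapsto v_n$, the element $\rho_\chi$ goes to $\lambda_\chi$ and $\zeta$ goes to $f$, up to such units. The claim follows from $\zeta=\sum\eps_D\rho_D$. It does not matter if $v_n$ and $\lambda_0$ vanish, since both occur only with the exponent $k\ge0$.
\end{proof}

\begin{proposition}\label{prop:local}
Assume \textup{(P1)--(P3)}. Suppose that $n=t(H)$ is finite, that $I_n$ maps to zero in $\cV$, and that $p\in\fm$ if $s_e\ne0$. Then $f\in\cV$ and $f^{p-1}\equiv s_e^{p-1}$ modulo $\fm$.
\end{proposition}
\begin{proof}
The point $(e,n_1)$ lies in $\supp(t)$. Suppose first that it is not in $U$. Then $s_e\in I_{n_1}$, so $s_e\in\fm$. If $s_H=0$, then $f=0$. Otherwise all $\eps_D$ are non-negative, and some primitive one is positive by \cref{lem:basis}. So $f\in\fm$ by \cref{lem:factor}.

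Now suppose that $(e,n_1)\in U$. Then $(H,n)\in U$ by (P1), and $p\in\fm$. By the two lemmas, $f\in\cV$, and both $f$ and $s_e$ are congruent to $v_{n_1}^{k(e)}$ times an element of $\F_p^\times$.
\end{proof}

\section{The conditions are necessary}\label{sec:necessary}

\begin{proposition}\label{prop:necessary}
If $X$ has a self-map $v$ realizing $s$, then \textup{(P1)} and \textup{(P2)} hold.
\end{proposition}
\begin{proof}
We can assume that $N=1$. The cofiber of $v$ has support $\supp(t)\setminus U$, which gives (P1).

For (P2) we pass to the subquotient, so the edge is $(Q,n)\to(e,n')$ with $(Q,n)\in U$. Let $E$ be Morava $E$-theory of height $n'$ with residue field $\F_p$, or periodic rational homology if $n'=0$. Put $B=F(EQ_+,R\wedge E)$. The ring $\Lambda=\pi_0^QB$ is finite over the complete Noetherian local ring $\Lambda_0=E^0(BQ)$, because $R$ is finite. Using periodicity we regard $v$ as an element of $\Lambda$, and we put $\Lambda'=\Lambda_0[v]$.

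There is a one-dimensional prime $\fp_0$ of $\Lambda_0$ that contains $I_n$ but no $x_\chi$ with $\chi\ne1$. For the circle, take the prime generated by the maximal ideal of $E_0$. For cyclic $Q$, the ring $E_0/I_n$ is a discrete valuation ring over which the $p$-divisible group has generic \'etale rank one. It has a point of order $|Q|$ over a finite extension, and this point defines $\fp_0$.

The ring $\Lambda_0$ is flat over $E_0$, so \eqref{eq:loc} gives
\[ \Lambda_{\fp_0}\cong(\Lambda_0)_{\fp_0}\otimes_{E_0}E_0(\Phi^QR). \]
This is non-zero, since the support of $E_0(\Phi^QR)$ is defined by $I_{t(Q)}$ and $t(Q)\le n$. So $\Lambda'$ has a prime $\fp$ over $\fp_0$. The normalization $\cV$ of $\Lambda'/\fp$ is a discrete valuation ring.

By compatibility and \eqref{eq:loc}, the image of $v$ in $\cV$ is $f=s_Q\eu(\alpha-\alpha^Q)^{-1}$. Here $n_1=n'$, so $v_{n_1}$ is a unit. The only primitive class is that of a faithful character $\psi$. By \cref{lem:factor}, $v$ is a unit times $x_\psi^\eps$. Hence $\eps\ge0$, with equality if and only if $v$ is a unit in $\cV$.

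The element $v-s_e$ restricts to a nilpotent element at the trivial group. Since $B$ is Borel complete, $1-a(v-s_e)$ is a unit in $\Lambda$ for every $a\in\Lambda'$. By finiteness its inverse lies in $\Lambda'$. So $v-s_e$ is in the Jacobson radical of $\Lambda'$, and hence maps into the maximal ideal of $\cV$. Therefore $v$ is a unit in $\cV$ if and only if $s_e$ is, that is, if and only if $(e,n')\in U$.
\end{proof}

\begin{proposition}\label{prop:necessaryP3}
If every finite $G$-spectrum with type function $t$ has a self-map realizing $s$, then \textup{(P3)} holds.
\end{proposition}
\begin{proof}
Let $K$, $H$ and $T$ be as in (P3), and put $\bar T=T/(H/K)$. Choose a basis $\psi_1,\dots,\psi_r$ of the characters of $\bar T$ and put $y_i=c_1(\psi_i)$. For $m\ge1$ consider
\[ Y=S(m\psi_1)\times\dots\times S(m\psi_r),\qquad B=F(Y_+,\bS_\Q). \]
The isotropy of the $T$-ring $B$ consists of subgroups of the circle $H/K$. At all of these, $\Phi^KX$ has type zero.

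Let $J\to\bS$ be the fiber of the unit of $R$. The composite $\Phi^KJ\to\bS\to B$ is null on all geometric fixed points. It is thus smash-nilpotent by \cite[Cor.~3.18]{BGH20}. So for large $a$ the unit of $B$ extends over $\Phi^KX'$, where $X'$ is the cofiber of $J^{\wedge a}\to\bS$.

The finite $G$-spectrum $X'$ is built from the spectra $R\wedge J^{\wedge i}$, and $R\wedge X'$ has $R$ as a retract. So its type function is $t$, and it has a self-map realizing $s$. Evaluating this self-map on $\bS\to X'$ gives an element $u\in\pi^T_{N\alpha^K}B$. Its underlying class is $s_K^N$, and the underlying class of its $H/K$-geometric fixed points is $s_H^N$.

Both $H_T^*(Y;\Q)=H^*(BT;\Q)/(y_1^m,\dots,y_r^m)$ and $H^*_{\bar T}(Y;\Q)$ are $\Q$ in degree zero. So in Borel cohomology the two classes are these constants. The localization theorem, with the residual $\bar T$-action, now shows that
\[ \phi=s_K\eu_T(\alpha^K-\alpha^H)/s_H \]
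satisfies $\phi^N=1$ in the localization of $H_T^*(Y;\Q)$ at $(y_1,\dots,y_r)$. This is an Artinian local $\Q$-algebra whose residue field is a rational function field over $\Q$. So $\phi=\pm1$ in it. As $m$ is arbitrary, $\phi=\pm1$.
\end{proof}

\section{The conditions are sufficient}\label{sec:sufficient}

We assume (P1)--(P3) and return to the setting of \cref{sec:realizations}.

\subsection{Abelian compact Lie groups}
The main step is to extend a realization over the trivial subgroup.

\begin{proposition}\label{prop:abelian}
Let $G=A$ be abelian and let $B=F(EA_+,R\wedge MU)$. If $s$ is realized in $B\wedge\tE A$, then it is realized in $B$.
\end{proposition}
\begin{proof}
By \cref{lem:closure} $i)$, the datum $s$ is realized in the pullback $B^\circ$ of $LB$ and $B\wedge\tE A$ over $LB\wedge\tE A$. Let $u$ be a central realization. We can assume that $N=1$.

Let $I\subseteq MU^*(BA)$ be generated by the Euler classes of a finite set of generators of the character group, together with $p$ if $s_e\ne0$. It contains every $x_\chi$. The fiber of $B\to B^\circ$ is $EA_+\wedge\operatorname{fib}(B\to LB)$, and its homotopy groups are $I$-power torsion. Let $\Lambda^\circ$ be the center of $\pi^A_{2*}B^\circ$, and let $\Lambda\subseteq\Lambda^\circ$ consist of the elements that come from $B$. These are commutative $MU^*(BA)$-algebras, $\Lambda^\circ/\Lambda$ is $I$-power torsion, and $u\in\Lambda^\circ$.

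\emph{Step 1: minimal primes.} Let $\fp$ be a minimal prime of $\Lambda^\circ$. It is homogeneous. Let $H$ be the subgroup such that $x_\chi\in\fp$ if and only if $\chi|_H=1$. We claim that every homogeneous $w\in\Lambda^\circ$ with $\Phi^Hw$ nilpotent lies in $\fp$.

Let $\psi_1,\dots,\psi_r$ generate the characters of $A/H$. By minimality there is a homogeneous $y\notin\fp$ such that all $yx_{\psi_i}$ are nilpotent. By \eqref{eq:loc} there is a product $x\notin\fp$ of Euler classes such that $xw$ is nilpotent after restriction to $H$. Then $xyw$ has nilpotent geometric fixed points at the subgroups of $H$. At any other subgroup some $x_{\psi_i}$ is invertible, so $y$ is nilpotent there. Hence $xyw$ is nilpotent, which proves the claim.

It follows that $t(H)$ is finite, that $I_{t(H)}\subseteq\fp$, and that $u=s_H\eu(\alpha-\alpha^H)^{-1}$ in the fraction field of $\Lambda^\circ/\fp$.

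\emph{Step 2: valuations.} Let $(\cV,\fm)$ be a valuation ring of this field that contains the image of $\Lambda$. If $I\not\subseteq\fm$, then $u\in\cV$, because a power of $I$ multiplies $u$ into $\Lambda$. If $I\subseteq\fm$, then $u\in\cV$ and $u^{p-1}\equiv s_e^{p-1}$ by \cref{prop:local}.

So $u$ is integral over $\Lambda$ modulo every minimal prime of $\Lambda^\circ$. The values at $u$ of the monic polynomials over $\Lambda$ form a multiplicative set. It meets every minimal prime and therefore contains zero. Thus $\Lambda'=\Lambda[u]$ is finite over $\Lambda$, and $I^c\Lambda'\subseteq\Lambda$ for some $c$.

Let $\mathfrak q\supseteq I$ be a prime of $\Lambda'$. It contains a minimal prime of $\Lambda'$, and this is the contraction of a minimal prime $\fp$ of $\Lambda^\circ$. Choose $\cV$ to dominate the image of $\Lambda'_{\mathfrak q}$. This shows that $u^{p-1}-s_e^{p-1}\in\mathfrak q$. So this difference lies in the radical of $I\Lambda'$.

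\emph{Step 3: the lift.} Recall that $s_e=0$ or $p\in I$. For $q=(p-1)p^j$ with $j$ large we therefore have
\[ u^q-s_e^q\in I^{c+1}\Lambda'\subseteq I\Lambda. \]
So $u^q$ lifts to a homogeneous element $\tilde u\in s_e^q+I\pi_*^AB$. The map $B\to B^\circ$ is an equivalence after applying $L$, and after applying $\Phi^H$ for $H\ne e$. It remains to check compatibility at $e$.

Euler classes restrict to zero at $e$, so $w=\Phi^e\tilde u-s_e^q$ vanishes if $s_e=0$. Otherwise $w$ is divisible by $p$. It is also $p$-power torsion, either because $t(e)>0$, or because $e\in U_0$ and $\Phi^eu_0=s_e$. Hence $w$ is nilpotent.
\end{proof}

\subsection{General compact Lie groups}

\begin{proof}[Proof of \cref{thm:main}]
Clearly (2) implies (1). \cref{prop:necessary,prop:necessaryP3} show that (1) implies (3), and they give the statement about a single $X$. If $U_0$ is empty, then $LR=0$, and the uniqueness statement is \cref{lem:unique}.

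Assume (3). By \cref{lem:unique}, a realization in $R$ has a central power. This acts on each $K(n)_*\Phi^HX$ by a scalar, and by compatibility the scalar is the required one. By \cref{prop:MU} it is therefore enough to realize $s$ in $E=R\wedge MU$. There is no infinite descending chain of subgroups, so we can assume that this has been done for all proper subgroups. By \cref{lem:closure} $iii)$, the datum $s$ is then realized in $F(Z_+,E)$ for every finite $G$-CW complex $Z$ without fixed points.

We use the following claim.

\smallskip
\emph{Let $\cF$ be a family, let $K$ be maximal in $\cF$, and let $\cF'$ be obtained by removing the conjugates of $K$. If $s$ is realized in $E\wedge\tE\cF$, then it is realized in $E'=E\wedge\tE\cF'$.}
\smallskip

Suppose that $\cF$ is generated by finitely many subgroups, one of which is $K$. Then $\cF'$ is the filtered union of the families obtained by replacing the generator $K$ by finitely many of its proper subgroups. By the claim and \cref{lem:closure} $ii)$, the datum $s$ is realized for one of these families. Start with the family of all subgroups, where the ring is zero, and iterate. By K\"onig's lemma the process stops, and it can only stop at the empty family. This realizes $s$ in $E$.

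To prove the claim, put $W=W_GK$, $Y=G\times_{N_GK}EW$ and $\widehat E=F(Y_+,E')$. The map $E'\to\widehat E$ is an equivalence after restriction to any group in $\cF$. Indeed, both sides vanish on $\cF'$, and the restriction of $E'$ to $K$ has isotropy at most $\{K\}$ while $Y^K=EW$ is contractible. So $E'$ is the pullback of $\widehat E$ and $E\wedge\tE\cF$ over $\widehat E\wedge\tE\cF$. By \cref{lem:closure} $i)$ it suffices to realize $s$ in $\widehat E$. There are three cases.

\emph{$K$ is not normal.} Then $\widehat E$ is a $G$-ring under $F((G/N_GK)_+,E)$, in which $s$ is realized.

\emph{$K$ is normal and $W$ is not abelian.} Let $Z$ be the projective space of an irreducible complex $W$-representation of dimension $d\ge2$. It has no fixed points, so there is a realization $u$ in $F(Z_+,\widehat E)$. Let $x\in MU^2(Z_{hW})$ be the Euler class of the tautological bundle. Then $F(Z_+,\widehat E)$ is a free $\widehat E$-module on $1,x,\dots,x^{d-1}$, as one checks after restriction to $K$. Likewise $F((Z\times Z)_+,\widehat E)$ is free on the products of these classes.

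By \cref{lem:unique} we can assume that the two pullbacks of $u$ to $Z\times Z$ agree. Comparing coefficients shows that $u$ comes from $\widehat E$. Its preimage is a realization, because $\widehat E\to F(Z_+,\widehat E)$ is split injective.

\emph{$K$ is normal and $W$ is abelian.} The isotropy of $\widehat E$ consists of subgroups containing $K$. The corresponding $W$-ring is $B=F(EW_+,\Phi^KR\wedge MU)$, and $\widehat E\wedge\tE\cF$ corresponds to $B\wedge\tE W$. The datum $s$ is realized in the latter, so \cref{prop:abelian} applies.
\end{proof}

\section{Representation spheres and examples}

\begin{proof}[Proof of \cref{thm:degrees}]
The degree function of a stable map is locally constant by \cref{lem:open}. Fix a prime $p$ and apply \cref{thm:main} with $t=0$ and $s=d$. A self-map of $\bS$ induces one of every $G$-spectrum, so (P1)--(P3) are necessary and sufficient for $p$-local existence. The locus consists of the points $(H,0)$ with $d(H)\ne0$ and the points $(H,n)$ with $p\nmid d(H)$.

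Condition (1) is the conjunction of (P1) and (P2) for circle edges of height zero with (P3) for $T=H/K$. For cyclic $Q$ and $\delta(H)=0$ we have
\[ \sum_{g\in Q}\delta(\langle K,g\rangle)=\sum_{\chi\ne1}m_\chi|\ker\chi|. \]
So condition (2) at $p$ is (P1) for all cyclic edges together with (P2) for those starting at height zero. This proves necessity. We now derive the remaining conditions from (1) and (2).

For (P3), note that by (1) the function $d$ is non-zero on all cotoral extensions of $K$. So $\delta$ vanishes on them, and the multiplicities in $\alpha^K$ add up to zero along each line of non-trivial characters of $T$. Hence $\eu_T(\alpha^K-\alpha^H)$ is constant, and its value can be computed on $H/K$.

Next consider an edge starting at $(H,n)$ with $n\ge1$. Let $K_i/K$ be the subgroup of order $p^i$ in $H/K$. Suppose first that $H/K$ is a circle. If $d(H)=0$, there is nothing to check. Otherwise all $\delta(K_i)$ are non-positive by (1). If $d(K)\ne0$, then (1) also gives
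\[ \nu_p(d(K))=\nu_p(d(H))-\sum_{i\ge1}\delta(K_i). \]
For $p\nmid d(H)$ the excess is
\[ \eps=-\delta(K)-\sum_{i\ge1}\big(p^{ni}-p^{n(i-1)}\big)\delta(K_i). \]
These two formulas give (P1) and (P2).

Suppose now that $H/K$ is cyclic and that $p\nmid d(H)$. Let $\eps_i\ge0$ be the excess of the edge $(H,0)\to(K_i,1)$ for $K_i\ne H$. Then
\[ \eps=\eps_0+\sum_{i\ge1}p^i\big(p^{ni}-p^{n(i-1)}\big)\eps_i\ge0. \]
If $\eps=0$, then $\eps_0=0$ and so $p\nmid d(K)$. Conversely, if $p\nmid d(K)$, then $p\nmid d(K_i)$ for all $i$, and all $\eps_i$ vanish. This gives (P2).

Finally, let $\mathcal D_N$ be the torsion-free group of degree functions of integral maps $S^{N\alpha}\to S^0$. For each $p$ we have found $N_p$ with $d^{N_p}\in(\mathcal D_{N_p})_{(p)}$. Choose $m\ge1$ with $md^{N_2}\in\mathcal D_{N_2}$. Let $N$ be a common multiple of $N_2$ and of the $N_p$ with $p\mid m$. Then $d^N$ lies in every localization $(\mathcal D_N)_{(p)}$, and hence in $\mathcal D_N$.
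\end{proof}

The next statement is a form of James periodicity. For finite groups, compare \cite{Bal23}.

\begin{corollary}\label{cor:james}
Let $X$ be a rationally trivial finite $p$-local $G$-spectrum. There is an equivalence $S^{N\alpha}\wedge X\simeq X$ for some $N\ge1$ if and only if $\delta$ vanishes on the isotropy of $X$.
\end{corollary}
\begin{proof}
A non-zero finite spectrum is not equivalent to a non-trivial shift of itself, so the condition is necessary. For the converse, put $s_H=1$ on the isotropy of $X$. Then $U=\supp(t)$. For an edge in $U$, the function $\delta$ vanishes on $H$ and on every group $K_i$ as above, so the excess is zero.
\end{proof}

\begin{example}[$G=\T$]
Let $X$ be a finite spectrum of type $n\ge1$ with trivial action, and let $\alpha=p^nz-z^p$. Put $s_e=v_n$, $s_{C_p}=0$ and $s_H=1$ for all other $H$. The edge $(\T,m)\to(e,m)$ has excess $p^m-p^n$. The edges $(C_{p^a},m)\to(e,m+1)$ with $a\ge2$ have excess $p^{m+1}-p^n$. The edges from $U$ to the subgroup $C_p$ have excess $1$, and all other edges from $U$ have excess $0$. So $X$ has a self-map that is an equivalence on $\Phi^\T$ and whose underlying map is a $v_n$-self map. It is the height $n$ analog of the $p$-th power map $S^z\to S^{z^p}$.
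\end{example}

\begin{example}[$G=\T^2$]\label{ex:torus}
Let $z_1$ and $z_2$ be the coordinate characters, let $H=\ker z_2$, and let $\alpha=z_1-z_1z_2$. The $G$-spectra $S(z_2)_+=G/H_+$ and $S(2z_2)_+$ have the same type function. Put $s=1$ on the subgroups of $H$. Since $\alpha|_H=0$, there is an equivalence $S^\alpha\wedge G/H_+\simeq G/H_+$ that realizes $s$. So (P1) and (P2) hold.

However, $\eu_G(\alpha)=a/(a+b)$, where $a=c_1(z_1)$ and $b=c_1(z_2)$. So (P3) fails. No positive power of this function is constant modulo $b^2$. The Borel cohomology argument in \cref{prop:necessaryP3} therefore shows that $S^{N\alpha}\wedge S(2z_2)_+$ is not equivalent to $S(2z_2)_+$ for any $N\ge1$. Thus the finite $G$-spectra with a given periodicity need not form a thick subcategory, and \cref{cor:james} fails without rational triviality.
\end{example}

\appendix
\section{Descent from complex cobordism}

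We prove \cref{prop:MU} by descending along Ravenel's $\mathbb E_2$-rings $\bS=X(1)\to X(2)\to\cdots$, whose colimit is $MU$. The filtration we use is the one from the proof of the nilpotence theorem \cite{DHS88}.

Put $A=X(n)$ and $A'=X(n+1)$. By \cite[Sec.~3]{Bea17}, $A'$ is the free $\mathbb E_1$-$A$-algebra on a pointed $A$-module of the form $A\cup e^{2n}$. Its James filtration is a multiplicative filtration $A=F_0\to F_1\to\cdots$ with colimit $A'$. The associated graded is the free $A$-algebra $A[b]$, with $b$ in degree $2n$ and filtration one.

\begin{lemma}\label{lem:james}
Let $J\to\bS$ be a map from a finite spectrum that becomes null in $A'$. Then there is a finite left $A$-module $F$ such that $F\wedge J\wedge J\to F$ is null and $A$ lies in the thick subcategory generated by $F$.
\end{lemma}
\begin{proof}
Choose $m\ge1$ such that $J\to F_m$ is null. In the spectral sequence of the filtration, $b$ is central. The differentials on its powers land in odd degrees, where $\pi_*A[b]$ is torsion. By the Leibniz rule there is a $q>2m$ such that $b^q$ lifts to $\pi_*(F_q/F_{q-2m})$.

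Right multiplication by this lift is an $A$-module map
\[ \Sigma^{2nq}F_{m-1}\to F_{q+m-1}/F_{q-m-1}. \]
Its composite with the projection to $F_{q+m-1}/F_{q-1}$ is an equivalence, as one sees on associated gradeds. Put $F=F_{q-1}$. It follows that the composite
\[ \Sigma^{-1}F_{q+m-1}/F\xrightarrow{\ \partial\ }F\xrightarrow{\ \pi\ }F/F_{q-m-1} \]
is null.

For every $i$ the map $F_i\wedge J\to F_{i+m}$ is null, since it factors through $F_i\wedge J\to F_i\wedge F_m$. Taking $i=q-1$ shows that $g\colon F\wedge J\to F$ factors through $\partial$. Taking $i=q-m-1$ shows that $g$ factors through $\pi\wedge J$. Hence $g\circ(g\wedge J)$ is null.

Left $A$-modules form a monoidal category in which $F$ is dualizable. Let $\phi\colon C\to A$ be the fiber of the coevaluation $A\to F\otimes_AF^\vee$. Since $F$ has even cells, $MU\wedge F$ is a non-zero free $MU\wedge A$-module. So $MU\wedge\phi$ is null. The nilpotence theorem, applied to the tensor algebra on $C^\vee$, shows that $\phi^{\otimes j}$ is null for some $j$. Then $A$ is a retract of the cofiber of $\phi^{\otimes j}$. This cofiber is built from finitely many modules $F\otimes_AM$ with $M$ finite, so it lies in the thick subcategory generated by $F$.
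\end{proof}

\begin{proof}[Proof of \cref{prop:MU}]
Fix a realization $w$ in $R\wedge MU$. Let $Z$ be a spectrum with a unit map $\bS\to Z$. Call $Z$ \emph{good} if some element of $\pi^G_\star(R\wedge Z)$ has the same image in $R\wedge MU\wedge Z$ as a positive power of $w$. The target of a unital map out of a good spectrum is good. If a filtered colimit is good, then so is one of its terms.

A ring spectrum $Z$ is good if and only if $s$ is realized in $R\wedge Z$. One direction is \cref{lem:unique} for $R\wedge MU\wedge Z$. For the other, compatibility is by definition tested after smashing with $MU$. The agreement with $u_0$ can also be tested there, because $\bS\to MU$ splits rationally.

Since $MU$ is good, so is some $X(n+1)$. It suffices to show that $A$ is good whenever $A'$ is.

By \cref{lem:closure} $i)$, the ring $A'\times_{A'\wedge A'}A'$ is good. It is the cofiber of $J'\wedge J'\to\bS$, where $J'$ is the fiber of $\bS\to A'$. Write $J'$ as a filtered colimit of finite spectra $J$. Then the cofiber of $J\wedge J\to\bS$ is good for one of them. For $F$ as in \cref{lem:james}, this cofiber has a unital map to $\End_A(F)$. So $\End_A(F)$ is good.

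It remains to show that the $A$-modules $M$ with $\End_A(M)$ good form a thick subcategory. Shifts are clear, and a retract $M'$ of $M$ gives a unital map $\End_A(M)\to\End_A(M')$. Let $f\colon M\to M'$ be a map between two such modules. By \cref{lem:closure} $i)$, the ring $D=\End_A(M)\times\End_A(M')$ is good. So is the pullback $D\times_{\End_A(M\oplus M')}D$, where one map is the diagonal inclusion and the other is its conjugate by
\[ \begin{pmatrix}1&0\\f&1\end{pmatrix}. \]
This pullback is the endomorphism ring of an object in the stable $\infty$-category of quadruples $(M_1,M_2,M_3,M_4)$ equipped with an equivalence $M_1\oplus M_2\simeq M_3\oplus M_4$. Taking the cofiber of the component $M_1\to M_4$ is an exact functor, and it sends our object to the cofiber of $f$. Hence the endomorphism ring of that cofiber is good.

By \cref{lem:james} we conclude that $\End_A(A)\simeq A$ is good.
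\end{proof}

\begin{thebibliography}{BHLM26}

\bibitem[Bal23]{Bal23} W. Balderrama, \emph{Equivalences of the form $\Sigma^VX\simeq\Sigma^WX$ in equivariant stable homotopy theory}, arXiv:2306.11000.

\bibitem[BC24]{BC24} M. Behrens and J. Carlisle, \emph{Periodic phenomena in equivariant stable homotopy theory}, arXiv:2406.19352.

\bibitem[Bea17]{Bea17} J. Beardsley, \emph{A theorem on multiplicative cell attachments with an application to Ravenel's $X(n)$ spectra}, arXiv:1708.03042.

\bibitem[BGH20]{BGH20} T. Barthel, J. P. C. Greenlees and M. Hausmann, \emph{On the Balmer spectrum for compact Lie groups}, Compos. Math. 156 (2020), 39--76; arXiv:1810.04698.

\bibitem[BGL22]{BGL22} P. Bhattacharya, B. Guillou and A. Li, \emph{An $\mathbb R$-motivic $v_1$-self-map of periodicity $1$}, Homology Homotopy Appl. 24 (2022).

\bibitem[BHLM26]{BHLM26} R. Burklund, M. Hausmann, I. Levy and L. Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

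\bibitem[BHZ24]{BHZ24} W. Balderrama, Y. Hou and S. Zhang, \emph{$C_{p^n}$-equivariant Mahowald invariants}, arXiv:2411.00421.

\bibitem[BHZ25]{BHZ25} W. Balderrama, Y. Hou and S. Zhang, \emph{Equivariant $v_{1,\vec0}$-self maps}, arXiv:2503.15852.

\bibitem[BS17]{BS17} P. Balmer and B. Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. 208 (2017), 283--326.

\bibitem[DHS88]{DHS88} E. Devinatz, M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988), 207--241.

\bibitem[GM95]{GM95} J. P. C. Greenlees and J. P. May, \emph{Equivariant stable homotopy theory}, in: Handbook of Algebraic Topology, North-Holland, 1995, 277--323.

\bibitem[HM25]{HM25} M. Hausmann and L. Meier, \emph{Invariant prime ideals in equivariant Lazard rings}, Geom. Topol. (2025).

\bibitem[HS98]{HS98} M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

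\bibitem[Lan69]{Lan69} P. Landweber, \emph{On equivariant maps between spheres with involutions}, Ann. of Math. 89 (1969), 125--137.

\bibitem[LMS86]{LMS86} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[MNN19]{MNN19} A. Mathew, N. Naumann and J. Noel, \emph{Derived induction and restriction theory}, Geom. Topol. 23 (2019), 541--636.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Cyclic length and chromatic fixed-point loss}, preprint, 2026.

\bibitem[tD79]{tD79} T. tom Dieck, \emph{Transformation groups and representation theory}, Lecture Notes in Math. 766, Springer, 1979.

\end{thebibliography}

\end{document}
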